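\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\title{Strongly minimal reducts of differential and difference fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\dcf}{\mathrm{DCF}}
\newcommand{\dcfa}{\mathrm{DCF}_{0,m}\mathrm{A}}
\newcommand{\acfa}{\mathrm{ACFA}}
\newcommand{\acf}{\mathrm{ACF}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
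\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove that every non-locally modular strongly minimal structure interpretable in a differentially closed field, or in an existentially closed difference field, of characteristic $0$ interprets an algebraically closed field. Any finite number of commuting derivations is allowed.
\end{abstract}
\maketitle

\section{Introduction}\label{secintro}

Zilber's trichotomy predicts that a field is the only possible reason for a strongly minimal structure not to be locally modular. Hrushovski's examples \cite{Hr} show that this is false in general, while Hrushovski and Zilber \cite{HZ} proved it for Zariski geometries. Much of the later work concerns the following question, asked for one theory $\TT$ of geometric origin at a time.

\begin{problem}[Restricted trichotomy for $\TT$]\label{problem}
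Does every non-locally modular strongly minimal structure interpretable in a model of $\TT$ interpret an infinite field?
\end{problem}

For algebraically closed fields, partial answers were given by Marker and Pillay \cite{MP}, Rabinovich \cite{Ra}, and Hasson and Sustretov \cite{HS}. Castle \cite{Ca1} settled characteristic $0$, and Castle, Hasson and Ye \cite{CHY} settled all characteristics. Kowalski and Randriambololona \cite{KR} began the study of algebraically closed valued fields, which was continued in \cite{HOP,CHY}. For o-minimal structures and compact complex manifolds, see \cite{EHP,Ca2}. In these settings the ambient theory carries a finite dimension theory, in the style of algebraic geometry.

We consider Problem \ref{problem} for differential and difference fields, where the trichotomy has had its best known applications. Here it is known for minimal sets \emph{with their full induced structure}. This is due to Hrushovski and Sokolovi\'c \cite{HSo} for one derivation (see also \cite{PZ}, and \cite{LS2} for several derivations), and to Chatzidakis and Hrushovski \cite{CH} for difference fields. Those theorems do not answer Problem \ref{problem}. The universe of a strongly minimal reduct may have infinite rank in the ambient field, and the field has to be defined from the relations of the reduct alone. The axiomatic framework of \cite{CHY} does not apply either, since algebraic closure in these theories fails the exchange property. To our knowledge, the problem has been open even for one derivation.

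Let $\dcf_{0,m}$ be the model companion of the theory of fields of characteristic $0$ with $m\geqslant 0$ commuting derivations. Let $\dcfa$ be the model companion of the theory of such fields with an automorphism commuting with the derivations. For $m=0$ these are $\acf_0$ and $\acfa_0$. Interpretations may use parameters.

\begin{theorem}\label{main}
Let $\M$ be a strongly minimal structure interpretable in a model of $\dcf_{0,m}$ or of $\dcfa$. If $\M$ is not locally modular, then $\M$ interprets an algebraically closed field.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item We assume nothing about the rank of the universe of $\M$, and we do not assume that $\M$ expands a group.
\item Theorem \ref{main} contains the trichotomy of \cite{Ca1} as the case of $\acf_0$. Neither that theorem nor the trichotomy theorems of \cite{HZ,HSo,CH} are used in the proof.
\item It follows that Zilber's dichotomy for minimal types holds in every reduct of a differentially closed field (Corollary \ref{reducts}).
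\end{enumerate}
\end{remark}

The plan is the one used in \cite{KR}, following \cite{MP,HaKo}. Slopes of $\M$-definable curves are computed in the ambient field, where they can be added and composed. The reduct notices a tangency because it lowers a number of intersection points. A field configuration made of slopes therefore gives one in $\M$.

In our setting a slope is a matrix of differential or difference operators, and there is no continuity of roots. We replace the topology by formal deformations, and count intersections by a version of Castle's argument for detecting closures \cite{Ca1,CHY}. We have no substitute for the purity of ramification, which those papers use to reduce to a one-dimensional universe. Instead we test tangency along a single generic vector $v$. The main new step, Proposition \ref{fullexists}, finds a family of curves whose slopes send $v$ to a generic vector. For such a family, tangency along $v$ is visible in $\M$ and forces the slopes to be equal.

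Section \ref{secprelim} sets up the linear algebra and the deformations. Section \ref{secproof} contains the proof of Theorem \ref{main}. Section \ref{secbeyond} gives a consequence for arbitrary reducts and describes the limits of the method.

\section{Preliminaries on differential and difference fields}\label{secprelim}

Let $\TT$ be $\dcf_{0,m}$ or $\dcfa$. The \emph{operators} are the derivations $\delta_1,\ldots,\delta_m$ and, in the second case, the automorphisms $\sigma^{\pm1}$. Let $\Theta$ be the set of monomials in the operators, and $\Theta(s)$ the set of those of length at most $s$.

We fix a monster model $\U$ of $\TT$ and a small elementary substructure $k$. Types, automorphisms, independence and $\acl$ are always taken over $k$. Tuples are finite and parameter sets are small.

\begin{theorem}[\cite{McG,CH,LS1}; for (4), \cite{Ko,Co}]\label{basics}
\leavevmode
\begin{enumerate}
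\item $\TT$ is model complete, and $\U$ eliminates imaginaries.
\item $\acl(B)$ is the algebraic closure of the field $k(\Theta B)$.
\item $\U$ is supersimple. Two sets are independent over $B$ if and only if their algebraic closures with $B$ are algebraically independent over $\acl(B)$.
\item The zero sets in $\U^l$ of polynomials in $\Theta x$ satisfy the descending chain condition.
\end{enumerate}
\end{theorem}

Let $D=\bigoplus_{\theta\in\Theta}\U\theta$ be the ring of linear operators. It is left Noetherian, and $\U$ is a left $D$-module. We fix an integer $d\geqslant 0$, to be specified in Section \ref{secgen}.

\begin{theorem}[Dimension polynomials, \cite{Jo1} and Chapters 5--6 of \cite{KLMP}]\label{hilbert}
Let $E$ be a $D$-module generated by a tuple $e$. For large $s$, the dimension of the $\U$-span of $\Theta(s)e$ is a polynomial in $s$, whose degree and leading coefficient depend only on $E$. The modules of degree at most $d$ are closed under submodules, quotients and extensions. For such modules, the non-negative integer $\dim E$, defined as $d!$ times the coefficient of $s^d$, is additive in exact sequences.
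\end{theorem}

The rest of this section is standard in substance; compare \cite{Jo2,PZ,MPS}. We give proofs in the form we need.

\begin{lemma}\label{injective}
The $D$-module $\U$ is injective. Homomorphisms to $\U$ separate the elements of any finitely generated $D$-module.
\end{lemma}
\begin{proof}
Let $E$ be finitely generated, hence finitely presented. The operators extend to the polynomial ring $\Sym_\U(E)$ and to its fraction field. Since $\U$ is existentially closed, any given non-zero element of $E$ has non-zero image under some homomorphism $E\to\U$.

Suppose $E$ contains $\U$ as a submodule, and write $1_E$ for its element $1$. The same argument applied to the polynomial ring $\Sym_\U(E)/(1_E-1)$ gives a retraction $E\to\U$. Injectivity follows by Baer's criterion.
\end{proof}

A \emph{linear group} is the solution set $H\subseteq\U^l$ of a submodule $I\subseteq D^l$. Thus $H=\Hom_D(D^l/I,\U)$. By Lemma \ref{injective}, $H$ determines $I$, and linear groups are closed under finite sums, intersections, and images and kernels of matrices over $D$.

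We say that $H$ is \emph{defined over $B$} if it is the kernel of a matrix of operators with coefficients in $\acl(B)$. This holds whenever $H$ is invariant under the automorphisms fixing $B$. Indeed, choose monomials forming a $\U$-basis of $D^l/I$. The coefficients expressing the other monomials in this basis are fixed by those automorphisms.

We put $\dim H=\dim D^l/I$ when the degree is at most $d$. This dimension is additive. Following \cite{CS}, we call $H$ \emph{strongly connected} if it has no proper linear subgroup of the same dimension. Additivity and Noetherianity give the following facts.
\begin{itemize}
\item $H$ has a smallest linear subgroup $H^0$ of the same dimension.
\item Images and finite sums of strongly connected groups are strongly connected. Hence any sum of strongly connected subgroups of $H$ equals a finite subsum.
\item If $K$ is strongly connected and $\dim(H+K)=\dim H$, then $K\subseteq H$.
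\end{itemize}

Let $\Der$ be the Lie ring of $k$-linear derivations $\U\to\U$ which commute with the operators. The module of K\"ahler differentials $\Omega=\Omega_{\U/k}$ is a $D$-module, and $\Der=\Hom_D(\Omega,\U)$. Let $\Omega_B$ be the submodule generated by the differentials of the elements of $B$. For a tuple $a$ we put
$$E(a/B)=\Omega_{Ba}/\Omega_B,\qquad T(a/B)=\{\partial a\ |\ \partial\in\Der,\ \partial B=0\}.$$
We set $\dim(a/B)=\dim E(a/B)$ when this is defined, and we omit $B$ if it is empty. Theorem \ref{hilbert} gives $\dim(ab/B)=\dim(a/B)+\dim(b/Ba)$.

\begin{lemma}\label{tangent}
\leavevmode
\begin{enumerate}
\item $T(a/B)$ is the linear group dual to $E(a/B)$, and it is defined over $Ba$. It is zero if and only if $a\in\acl(B)$.
\item For $B\subseteq B'$, the tuple $a$ is independent from $B'$ over $B$ if and only if $T(a/B')=T(a/B)$. If $a_1,\ldots,a_l$ are independent over $B$, then $T(a_1\ldots a_l/B)=\prod_iT(a_i/B)$.
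\item If $b\in\acl(Ba)$, there is a matrix $P$ of operators over $\acl(Ba)$ such that $\partial b=P\partial a$ for all $\partial\in\Der$ vanishing on $B$.
\item If $H$ is a linear group defined over $B$ and $v\in H$, then $T(v/B)\subseteq H$. Equality holds for some $v\in H$, and it determines the quantifier-free type of $v$ over $\acl(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In characteristic $0$, elements are algebraically independent over $\acl(B)$ exactly when their differentials are linearly independent modulo $\Omega_B$. So the Hilbert function of $E(a/B)$ is the transcendence degree of $\Theta(s)a$ over $\acl(B)$. Together with Lemma \ref{injective}, this gives (1) and (2). For (3), differentiate minimal polynomials.

For (4), let $F=\acl(B)$. A derivation in $\Der$ vanishing on $B$ commutes with the operators over $F$, so it preserves $H$. Write the module of $H$ as $\U\otimes_FE_F$. An element $v\in H$ gives a homomorphism $\Sym_F(E_F)\to\U$, which is injective exactly when $T(v/B)=H$. An injective one exists by existential closedness and saturation.
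\end{proof}

If equality holds in (4), we call $v$ \emph{generic in $H$ over $B$}. Such a vector lies in no proper linear subgroup of $H$ defined over $B$.

Let the operators act on $\U((\eps))$ coefficientwise, and embed $\U((\eps))$ in a model $\U^*$ of $\TT$. Then $\U\prec\U^*$.

\begin{definition}
A \emph{deformation} is a $k$-algebra homomorphism $g:\U\to\U[[\eps]]$ which commutes with the operators and is the identity modulo $\eps$.
\end{definition}

By model completeness, deformations are elementary maps into $\U^*$. We extend them to $\U[[\eps]]$ by $g(\sum u_i\eps^i)=\sum g(u_i)\eps^i$, so that they can be composed. The coefficient of $\eps$ in a deformation belongs to $\Der$. Conversely, $\exp(\eps^l\partial)$ is a deformation for all $\partial\in\Der$ and $l\geqslant1$.

\begin{lemma}\label{series}
\leavevmode
\begin{enumerate}
\item Let $L=\acl(L)\subseteq\U$. An element of $\U((\eps))$ which is algebraic over $L((\eps))$ in the sense of $\U^*$ belongs to $L((\eps))$.
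\item If $g,h$ are deformations and $g(c)\equiv h(c)$ modulo $\eps^l$, then the coefficient of $\eps^l$ in $g(c)-h(c)$ belongs to $T(c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The field $L((\eps))$ is closed under the operators, and its algebraic closure is the field of Puiseux series over $L$.

(2) The maps $g,h$ agree modulo $\eps^l$ on $k(\Theta c)$. On this field the coefficient of $\eps^l$ in $g-h$ is a derivation commuting with the operators. It defines a homomorphism $\Omega_c\to\U$, which extends to $\Omega$ by Lemma \ref{injective}.
\end{proof}

\begin{lemma}[Implicit functions]\label{ift}
Consider finitely many conditions on unknown deformations $g_i$. Each has the form $g_i(c)=g_j(c)$ or $g_i(c)=h(c)$, where the tuple $c$ and the deformation $h$ are given and depend on the condition. Associate to it the equation $\partial_ic-\partial_jc=e$ or $\partial_ic=e$, respectively. Suppose these equations have a common solution in $\Der$ for every choice of right-hand sides $e\in T(c)$. Then the conditions have a common solution.

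In particular, if $c_1,c_2$ are independent and $h_1,h_2$ are deformations, then some deformation agrees with $h_1$ on $c_1$ and with $h_2$ on $c_2$.
\end{lemma}
\begin{proof}
The identity maps satisfy the conditions modulo $\eps$. Suppose the $g_i$ satisfy them modulo $\eps^l$. By Lemma \ref{series}(2), the errors in degree $l$ lie in the groups $T(c)$. Hence they are removed by replacing $g_i$ with $g_i\circ\exp(\eps^l\partial_i)$ for suitable $\partial_i$. This process converges $\eps$-adically. The last statement follows from Lemma \ref{tangent}(2).
\end{proof}

\section{The proof}\label{secproof}

Throughout this section, $\M$ is a strongly minimal structure interpretable in a model of $\TT$, and $\M$ is not locally modular.

\subsection{Standard reductions}\label{secstan}
Strongly minimal theories eliminate $\exists^\infty$ in all imaginary sorts. Hence interpreting an infinite field is unaffected by passing to an elementary extension and naming parameters. We may therefore assume that the universe $M\subseteq\U^l$ and the basic relations of $\M$ are definable over $k$. We name the elements of $M\cap k^l$ in $\M$, and we do so again whenever $k$ is enlarged. These elements form an elementary substructure, so $\M$ has weak elimination of imaginaries.

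We write $\cl$ and $\rk$ for algebraic closure and Morley rank in $\M$ and in its elementary extension $\M^*$ defined in $\U^*$. Note that $\cl(B)\subseteq\acl(B)$, and that deformations preserve $\M$-types. The words ``independent'' and ``conjugate'' refer to $\U$, unless $\M$ is mentioned. An \emph{$N$-circuit} is a tuple in $M^N$ of rank $N-1$ in which any $N-1$ coordinates are $\M$-independent.

\begin{lemma}\label{curves}
After enlarging $k$, there are $N$-circuits for all $N\geqslant3$, and there is a complete $\M$-type $C$ of $4$-circuits $(a,b,t)$, where $t=(t_1,t_2)$, with the following properties.
\begin{enumerate}
\item If $(a,b,t)$ and $(a',b',t)$ realize $C$, then $t\in\cl(a,b,a',b')$ or $\cl(a,b)=\cl(a',b')$.
\item If $(a,b,t)$ and $(a,b,t')$ realize $C$, then $a,b\in\cl(t,t')$ or $\cl(t)=\cl(t')$.
\end{enumerate}
The same holds after any further enlargement of $k$.
\end{lemma}
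\begin{proof}
We work in $\M^{\mathrm{eq}}$. By \cite[Ch.~2, Prop.~2.6]{Pi}, some stationary type of rank one of a pair $(a,b)$ has canonical base of rank at least two. This base is interalgebraic with an independent real tuple. Name all but two coordinates of that tuple, and call the remaining pair $t$. Then $\rk(t)=\rk(a,b)=2$ and $\rk(a,b,t)=3$, and the canonical base of $\stp(a,b/t)$ is interalgebraic with $t$. All this is preserved by non-forking extensions. Let $C$ be the type of $(a,b,t)$.

Suppose a non-algebraic imaginary $c$ were algebraic both over $(a,b)$ and over $t$. Then $\rk(a,b/c)=1$, so $t\in\cl(c)\subseteq\cl(a,b)$, which is false. In particular, $(a,b,t)$ is a $4$-circuit. If the canonical base of $\stp(t/a,b)$ had rank one, it would be such an imaginary. Hence it is interalgebraic with $(a,b)$.

In (1), if $t\notin\cl(a,b,a',b')$, then $\stp(t/a,b,a',b')$ does not fork over either pair. Its canonical base is therefore interalgebraic with both pairs. Item (2) is symmetric.

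Naming one coordinate of a $4$-circuit gives a $3$-circuit. Given independent $z_1,\ldots,z_{N-1}$, put $y_1=z_1$ and choose $3$-circuits $(y_i,z_{i+1},y_{i+1})$. Then $(z_1,\ldots,z_{N-1},y_{N-1})$ is an $N$-circuit.
\end{proof}

\subsection{Generic points}\label{secgen}
By Theorem \ref{basics}(4), the closure of $M$ has finitely many irreducible components over $k$. By compactness, each has a generic point lying in $M$. Transcendence degrees do not increase under specialization, so one of these points has the eventually largest dimension polynomial among all elements of $M$. Let $d$ be the degree of this polynomial, and let
$$n=\max\{\dim(a)\ |\ a\in M\}>0.$$
Neither number changes when $k$ is enlarged. Below, $\dim$ is only applied to tuples algebraic over finitely many elements $a\in M$ and vectors in the groups $T(a)$. So it is always defined.

We call $a\in M$ \emph{generic over $B$} if $\dim(a/B)=n$. For a tuple $c$ from $M$ and $B\subseteq M$, we have $\dim(c/B)\leqslant n\rk(c/B)$. As in \cite{Ca1}, we call $c$ \emph{coherent over $B$} if equality holds. By additivity, if $c$ is coherent over $B$ and $c'\in\cl(Bc)$, then $c'$ is coherent over $B$ and $c$ is coherent over $Bc'$.

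In general, forking need not lower $\dim$. Non-local modularity rules out this difficulty for generic elements of $M$.

\begin{lemma}\label{rigid}
After enlarging $k$, every $e\in M$ which is generic over a set $B$ is independent from $B$.
\end{lemma}
\begin{proof}
Among the pairs $(a_0,B_0)$ with $a_0\in M$ generic over $B_0$, choose one with $\mathrm{SU}(a_0/B_0)$ minimal. Enlarge $k$ to contain $B_0$, keeping $a_0$ independent. The assertion then holds for all conjugates of $a_0$.

Let $e$ be any generic element. Choose conjugates $a,b$ of $a_0$ with $a,b,e$ independent. This triple has dimension $3n$, hence rank $3$. So there is $t=(e,t_2)$ such that $(a,b,t)$ realizes $C$. Let $(a',b')$ be a conjugate of $(a,b)$ over $t$, independent from $(a,b)$ over $t$. By coherence, $\dim(a',b'/a,b,t)=n$. Lemma \ref{curves}(1) now gives $t\in\cl(c)$, where $c=(a,b,a',b')$. Hence $\dim(c)=4n$.

Suppose $e$ is generic over $B$. We may move $c$ over $e$ so that it is independent from $B$ over $e$. Then $\dim(c/B)=4n$. Each coordinate of $c$ is a conjugate of $a_0$ and is generic over $B$ and the preceding coordinates. Therefore $c$ is independent from $B$, and so is $e\in\acl(c)$.
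\end{proof}

The field $k$ is now fixed. Applying Lemma \ref{rigid} to an $\M$-basis of $c$ over $B$, we get the following.

\begin{lemma}\label{coherent}
Let $c$ be coherent over $B\subseteq M$, and let $B\subseteq B'$. Then $c$ is independent from $B'$ over $B$ if and only if $\dim(c/B')=\dim(c/B)$. \qed
\end{lemma}

We use two consequences without comment. Inside the $\cl$-closure of a coherent tuple, independence agrees with $\M$-independence. Also, two coherent tuples which are independent over a common subtuple form a coherent tuple together.

\subsection{Counting intersections}\label{seccount}
We show here that the rank drops when two independent coordinates collide. The device of cutting with generic hypersurfaces through the limit point comes from \cite{Ca1}.

Fix $N\geqslant3$ and the $\M$-type $Z$ of an $N$-circuit. For $w,z\in M^N$ and $p=(p_1,\ldots,p_N)\in(M^2)^N$, we say that $(w,z)$ \emph{lies on} $p$ if $z$ realizes $Z$ and every $(w_i,z_i,p_i)$ realizes $C$. In that case $z_i\in\cl(w_i,p_i)$ and $\rk(z,p/w)\leqslant2N-1$. We use the same terminology in elementary extensions of $\M$.

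\begin{lemma}\label{twopoints}
Suppose $(w,z)$ and $(w',z')$ lie on $p$.
\begin{enumerate}
\item If $w_i'\notin\cl(w_i)$ for some $i$, then $\rk(p/w,w')\leqslant2N-2$.
\item If $w_i'\notin\cl(w_i)$ for all $i$ and $\rk(p/w,w')=2N-2$, then for all $i$ we have $p_i\in\cl(w_i,z_i,w_i',z_i')$ and $\rk(p_i/w,w')=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $i$ \emph{good} if $p_i\in\cl(w_i,z_i,w_i',z_i')$. If $i$ is good, then $p_i$ is $\M$-algebraic over $w,w'$ and the other $p_l$, because $z$ and $z'$ are circuits.

If $i$ is not good and $w_i'\notin\cl(w_i)$, then Lemma \ref{curves}(1) and exchange give $z_i\in\cl(w_i,w_i')$. In this case $\rk(p_i/w,w')\leqslant1$ and $\rk(z/w,w')\leqslant N-2$. Since $\rk(p/w,z)\leqslant N$, item (1) follows in both cases.

In (2), if no index is good, then the rank is at most $N<2N-2$. If some but not all indices are good, it is at most $2N-3$. So all indices are good, and any $N-1$ of the $p_l$ have rank $2N-2$ over $w,w'$.
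\end{proof}

\begin{prop}\label{collision}
Let $w\in M^N$ have generic coordinates, and let $w_i^*=h_i(w_i)$ for deformations $h_1,\ldots,h_N$. If $w_1=w_2$ and $\rk(w_1^*,w_2^*)=2$, then $\rk(w)<\rk(w^*)$.
\end{prop}
\begin{proof}
Let $q$ be the $\M$-type of $w^*$ and $r$ its rank. Suppose that $\rk(w)\geqslant r$. By the hypothesis, every realization $w'$ of $q$ satisfies $w_i'\notin\cl(w_i)$ for $i=1$ or $i=2$.

Let $F$ be the set of all coefficients of $w^*$. Choose $(2N-1)r$ elements of $M$, generic and independent over $F$, and call them
$$z_i^j\ \ (i<N),\qquad e_i^j\ \ (i\leqslant N),\qquad\text{for } j=1,\ldots,r.$$
Complete each $z^j$ to a realization of $Z$. Choose $p_i^j$ with first coordinate $e_i^j$ so that $(w,z^j)$ lies on $p^j$. By Lemma \ref{ift}, some deformation sends $w_i$ to $w_i^*$ and fixes $z_i^j$ and $e_i^j$. Let $p_i^{*j}$ be the image of $p_i^j$ under it. Then $(w^*,z^j)$ lies on $p^{*j}$. We write $z,p,p^*$ for the tuples of all the $z^j,p^j,p^{*j}$.

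By Lemma \ref{series}(1), the chosen elements are $\M$-independent over $w^*$ as well as over $w$. Hence
$$\rk(p/w)=\rk(p^*/w^*)=(2N-1)r,\qquad\dim(p/w)=n(2N-1)r.$$

\noindent\textbf{Claim 1.} \emph{Both $p$ and $p^*$ have rank $2Nr$.}
\begin{proof}[Proof of Claim 1]
We argue in a saturated model of the theory of $\M$, and the argument is the same for $p$ and $p^*$. Let $j\leqslant r$, and suppose $B=(p^1,\ldots,p^{j-1})$ has rank $2N(j-1)$. Then $\rk(w/B)=\rk(w)-(j-1)>0$ and $\rk(p^j/Bw)=2N-1$.

Suppose $\rk(p^j/B)<2N$, so that $w$ and $p^j$ are $\M$-independent over $B$. Take an $\M$-independent copy $(w',z')$ of $(w,z^j)$ over $Bp^j$. Then $\rk(p^j/Bww')=2N-1$, and $w_i'\notin\cl(w_i)$ whenever $w_i\notin\cl(B)$. This contradicts Lemma \ref{twopoints}(1). The claim follows by induction on $j$.
\end{proof}

Let $S(p)$ be the set of all $(w',z'^1,\ldots,z'^r)$ such that $w'$ realizes $q$ and $(w',z'^j)$ lies on $p^j$ for every $j$. Define $S(p^*)$ in the same way. In any elementary extension, an element of $S(p)$ satisfies
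$$\rk(w',z',p)\leqslant r+(2N-1)r=\rk(p).$$
So the type-definable set $S(p)$ consists of tuples from $\cl(p)$. It is therefore finite, and its elements are tuples from $M$. By Claim 1, $p$ and $p^*$ have the same $\M$-type, so $|S(p)|=|S(p^*)|$.

Fix $(w',z')\in S(p)$. Put $x_i^j=(w_i,z_i^j)$ and $y_i^j=(w_i',z_i'^j)$.

\medskip\noindent\textbf{Claim 2.} \emph{For all $i,j$, the pairs $x_i^j$ and $y_i^j$ are independent.}
\begin{proof}[Proof of Claim 2]
By Lemma \ref{twopoints}(1),
$$n(2N-1)r=\dim(p/w)\leqslant\dim(w'/w)+\sum_j\dim(p^j/w,w')\leqslant nr+n(2N-2)r.$$
So equality holds throughout. In particular, $w'$ is coherent over $w$ and $\M$-independent from $w$. No coordinate of $w'$ lies in $\cl(\emptyset)$, since this is true of $w^*$. Hence each $w_i'$ is generic over $w$.

Moreover, each $p^j$ is coherent of rank $2N-2$ over $w,w'$. Lemma \ref{twopoints}(2) gives $\dim(p_i^j/w,w')=2n$, and then $\dim(z_i^j,z_i'^j/w,w')=2n$. Thus $\dim(x_i^j,y_i^j)=4n$, and Lemma \ref{rigid} applies.
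\end{proof}

\noindent\textbf{Claim 3.} \emph{There is a deformation $g$ with $g(w',z')\in S(p^*)$.}
\begin{proof}[Proof of Claim 3]
Deformations preserve $q$, $Z$ and $C$. So it suffices to find deformations $g$ and $g_i^j$ with
$$g_i^j(y_i^j)=g(y_i^j),\qquad g_i^j(p_i^j)=p_i^{*j}.$$
By Lemma \ref{ift}, we have to solve
$$\partial_i^jy_i^j-\partial y_i^j=\alpha_i^j,\qquad\partial_i^jp_i^j=\beta_i^j$$
for given $\alpha_i^j\in T(y_i^j)$ and $\beta_i^j\in T(p_i^j)$. Choose $\xi_i^j\in\Der$ with $\xi_i^jp_i^j=\beta_i^j$. By Claim 2, some $\eta_i^j\in\Der$ agrees with $\xi_i^j$ on $x_i^j$ and sends $y_i^j$ to $\alpha_i^j$. Then $\beta_i^j-\eta_i^jp_i^j\in T(p_i^j/x_i^j)$.

By the choice of the $e_i^j$, we have $T(p/w,z)=\prod_{i,j}T(p_i^j/x_i^j)$. So a single $\partial\in\Der$ satisfies $\partial p_i^j=\beta_i^j-\eta_i^jp_i^j$ for all $i,j$. Now put $\partial_i^j=\partial+\eta_i^j$.
\end{proof}

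By Claim 3, every element of $S(p)$ is the constant term of an element of $S(p^*)$. But $S(p^*)$ also contains $(w^*,z)$, whose constant term $(w,z)$ is not in $S(p)$. Hence $|S(p^*)|>|S(p)|$, a contradiction.
\end{proof}

\subsection{Calculus of slopes}\label{seccalc}
Let $(a,b,t)$ be a coherent tuple, where $a,b\in M$, $a\notin\cl(t)$ and $b\in\cl(a,t)$. Then $a$ is independent from $t$. By Lemma \ref{tangent}, the rule
$$A(\partial a)=\partial b\qquad(\partial\in\Der,\ \partial t=0)$$
defines a map $A:T(a)\to T(b)$. It is given by a matrix of operators over $\acl(a,t)$. If $b\in\cl(t)$, then $A=0$. Otherwise the roles of $a$ and $b$ are symmetric, and $A$ is bijective.

\begin{definition}
If $b\notin\cl(t)$, we call $(a,b;t)$ a \emph{link} from $a$ to $b$, and we call $A$ its \emph{slope}.
\end{definition}

Thus a link is a plane curve of $\M$ together with a generic point on it. Every coherent realization of $C$ is a link. If $(e_1,\ldots,e_l,b)$ is a coherent circuit, then Lemma \ref{tangent} gives
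\begin{equation}\label{partials}
\partial b=A_1\partial e_1+\ldots+A_l\partial e_l\qquad\text{for all }\partial\in\Der.
\end{equation}
Here $A_i$ is the slope of the link from $e_i$ to $b$ whose parameters are the other $e_j$.

\begin{lemma}\label{difference}
Let $(a,b;t)$ and $(a,b;t')$ be links with slopes $A$ and $A'$. Suppose $a,b$ are independent, and $t,t'$ are independent over $(a,b)$. If $a\in\cl(t,t')$, then $A-A'$ is surjective. Otherwise $A=A'$.
\end{lemma}
\begin{proof}
The tuple $(a,b,t,t')$ is coherent. If $a\notin\cl(t,t')$, then $(a,b;tt')$ is a link, and its slope equals both $A$ and $A'$.

If $a\in\cl(t,t')$, then $\rk(t,t')=2+(\rk(t)-1)+(\rk(t')-1)$, so $t$ and $t'$ are independent. Given $u\in T(b)$, choose $\xi\in\Der$ with $\xi a=0$ and $\xi b=u$. Then choose $\partial\in\Der$ with $\partial t=0$ and $\partial t'=\xi t'$. We get $\partial b=A\partial a$ and $\partial b-u=A'\partial a$. Hence $u=(A-A')\partial a$.
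\end{proof}

The next lemma says that no part of the slope is constant in the family $C$. It plays the role of the observation in \cite{KR} that the derivative of a non-affine curve takes infinitely many values.

\begin{lemma}\label{nonconstant}
Let $(a,b,t)$ be a coherent realization of $C$, with slope $A$. Let $F$ be a set containing $a,b$, let $P$ be a matrix of operators over $\acl(F)$, and let $v$ be generic in $T(a)$ over $F$. If $t$ is independent from $(F,v,PAv)$ over $(a,b)$, then $P$ vanishes on $T(b)$.
\end{lemma}
\begin{proof}
We have $PAv\in\acl(F,v,t)$, so the hypothesis gives $PAv\in\acl(F,v)$. Let $t'$ be a conjugate of $t$ over $\acl(F,v)$ which is independent from $t$ over this set, and let $A'$ be the corresponding slope. Then $P(A-A')v=0$. Since $v$ is generic in $T(a)$ over $(F,t,t')$, the map $P(A-A')$ vanishes on $T(a)$.

The tuples $t,t'$ are independent over $(a,b)$, so $\cl(t)\neq\cl(t')$. By Lemmas \ref{curves}(2) and \ref{difference}, $A-A'$ is surjective.
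\end{proof}

\begin{lemma}\label{connected}
If $b\in M$ is generic, then $T(b)$ is strongly connected.
\end{lemma}
\begin{proof}
Extend $b$ to a coherent realization $(a,b,t)$ of $C$, with slope $A$. Let $v$ be generic in $T(a)$ over $(a,b,t)$. Write $T(b)^0=\ker P$, with $P$ over $\acl(b)$. The group $PT(b)$ has dimension $0$ and is defined over $b$. Hence $\dim(PAv/b)=0$, and so $\dim(t/a,b,v,PAv)=n$. By Lemmas \ref{coherent} and \ref{nonconstant}, $P$ vanishes on $T(b)$.
\end{proof}

\subsection{Variation of slopes}\label{secvar}

\begin{definition}
A link $(a,b;t)$ with slope $A$ is \emph{full} if $a,b$ are independent and $\dim(Av/a,b,v)=n$ for $v$ generic in $T(a)$ over $(a,b,t)$.
\end{definition}

By Lemma \ref{tangent}(4), this does not depend on the choice of $v$. By Lemma \ref{connected}, the dimension condition is equivalent to $T(Av/a,b,v)=T(b)$. We will show that full links exist. The possible obstruction has the following form.

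\begin{definition}
A \emph{distribution} $H$ over a set $F$ assigns to each $e\in M$ generic over $F$ a linear group $H(e)\subseteq T(e)$ defined over $Fe$. We require that $AH(a)=H(b)$ whenever $A$ is the slope of a link $(a,b;t)$ independent from $F$.
\end{definition}

A distribution over $F$ restricts to one over any larger set. Finite sums and intersections of distributions are distributions. Any two elements generic over $F$ are joined to a third by links independent from $F$. Hence $\dim H(e)$ is a constant $\dim H$, and inclusions between distributions can be checked at one point. We write $T$ for the distribution $e\mapsto T(e)$. By Lemma \ref{connected}, $H\neq T$ if and only if $\dim H<n$.

The next lemma is modelled on the Chinese remainder theorem for normal subgroups of a perfect group. A mixed second derivative takes the place of the commutator.

\begin{lemma}\label{crt}
Let $H_1,H_2,H_3$ be distributions over $F$ with $H_1+H_3=H_2+H_3=T$. Then $(H_1\cap H_2)+H_3=T$.
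\end{lemma}
\begin{proof}
Let $(a,b,t)$ be a coherent realization of $C$ independent from $F$, with slope $A$. Let $v_2\in H_2(a)$ and $v_3\in H_3(a)$ be generic and independent over $(F,a,b,t)$. Then $v=v_2+v_3$ is generic in $T(a)$ over the same set. Put $F'=F\cup\{a,b,v_2,v_3\}$ and $u_i=Av_i$.

The element $t_1$ is independent from $F'$. So for each $\tau\in T(t_1)$ there is $\partial_\tau\in\Der$ which vanishes on $F'$ and sends $t_1$ to $\tau$. Since $u_i\in\acl(F',t_1)$, the vector $\partial_\tau u_i$ depends only on $\tau$, and it is additive in $\tau$. The group $H_i(b)$ contains $u_i$ and is defined over $F'$. Therefore
\begin{equation}\label{first}
\partial_\tau u_i\in H_i(b)\qquad(i=2,3).
\end{equation}
We claim that for every distribution $H$ over $F$,
\begin{equation}\label{second}
\tau\in H(t_1)\quad\Longrightarrow\quad\partial_\tau u_2\in H(b).
\end{equation}
Since $(t_1,t_2;a,b)$ is a link, we have $\partial_\tau t_l\in H(t_l)$ for $l=1,2$. Choose $\partial'\in\Der$ vanishing on $(F,t)$ with $\partial'a=v_2$, so that $\partial'b=u_2$. The bracket $\eta=\partial_\tau\partial'-\partial'\partial_\tau$ satisfies
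$$\eta a=0,\qquad\eta t_l=-\partial'(\partial_\tau t_l),\qquad\eta b=\partial_\tau u_2.$$
The group $H(t_l)$ is defined over $(F,t)$, so $\partial'$ preserves it. Thus $\eta t_l\in H(t_l)$. Applying \eqref{partials} to the circuit $(a,t_1,t_2,b)$, we get $\eta b\in H(b)$. This proves \eqref{second}.

Write an arbitrary $\tau\in T(t_1)$ as $\tau_1+\tau_3$ with $\tau_i\in H_i(t_1)$. By \eqref{first} and \eqref{second},
$$\partial_\tau(Av)=\partial_{\tau_1}u_2+\partial_{\tau_3}u_2+\partial_\tau u_3\in(H_1\cap H_2)(b)+H_3(b).$$
Write the group on the right as $\ker P$, with $P$ over $\acl(F,b)$. Then $T(PAv/F')=0$, so $PAv\in\acl(F')$. By Lemma \ref{nonconstant}, $P$ vanishes on $T(b)$.
\end{proof}

\begin{prop}\label{fullexists}
Every generic $o\in M$ is the initial point of a full link.
\end{prop}
\begin{proof}
Let $v$ be generic in $T(o)$ over $o$, and put $F_0=\{o,v\}$. Call a link $(o,e;t)$ \emph{admissible} if $e$ is generic over $F_0$ and $(e,t)$ is independent from $v$ over $o$. For such a link, with slope $A_t$, put
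$$K_t(e)=T(A_tv/F_0,e)\subseteq T(e).$$
This group is an image of $\prod_iT(e_i)$, where $(e_i)$ is an $\M$-basis of $t$ over $(o,e)$. So it is strongly connected. We need an admissible link with $K_t(e)=T(e)$.

For $e$ generic over $F_0$, let $K(e)$ be the sum of the groups $K_t(e)$ over all admissible links from $o$ to $e$. Such links exist, by Lemma \ref{curves}. The sum equals a finite subsum, so $K(e)$ is a strongly connected linear group. It is invariant over $(F_0,e)$, hence defined over this set. By applying an automorphism over $(F_0,e)$, we can take the finitely many summands to come from links independent over $(F_0,e)$ from any prescribed set.

\smallskip
\textbf{Step 1.} \emph{$K$ is a distribution over $F_0$.}

Let $(e,e';s)$ be a link independent from $F_0$, with slope $A_s$. Let $(o,e;t)$ be admissible and independent from $(e',s)$ over $(F_0,e)$. Then $(e',s)$ is independent from $(F_0,t)$ over $e$. Hence $(o,e,e',t,s)$ is coherent, and $e,t,s$ are independent. It follows that $(o,e';ts)$ is an admissible link with slope $A_sA_t$. Moreover,
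$$K_{ts}(e')\supseteq T(A_sA_tv/F_0,e,e',s)=A_sK_t(e).$$
So $A_sK(e)\subseteq K(e')$, and equality follows by symmetry.

\smallskip
\textbf{Step 2.} \emph{$K=T$.}

Suppose not. Among all distributions $H$ with $K\subseteq H\neq T$, over all sets $F\supseteq F_0$, choose one of maximal dimension. Take conjugates $(o_i,v_i,F_i,K_i,H_i)$ of $(o,v,F,K,H)$ for $i=1,\ldots,n+1$, with the $F_i$ independent.

We first check that $K_j\not\subseteq H_i$ for $i\neq j$. Take a realization $(o_j,b,t)$ of $C$ with $b,t_1$ generic and independent over $F_iF_j$, and let $A$ be its slope. Write $H_i(b)=\ker P$, with $P$ over $\acl(F_i,b)$. If $K_j\subseteq H_i$, then
$$T(Av_j/F_i,o_j,b,v_j)\subseteq K_j(b)\subseteq\ker P,$$
so $PAv_j\in\acl(F_i,o_j,b,v_j)$. The vector $v_j$ is generic in $T(o_j)$ over $(F_i,o_j,b)$. Lemma \ref{nonconstant} then gives $H_i=T$, which is false.

Since the groups $K_j(e)$ are strongly connected, we get $\dim(H_i+H_j)>\dim H_i$. By maximality, $H_i+H_j=T$ for all $i\neq j$. Lemma \ref{crt} and induction on $l$ give $(H_1\cap\ldots\cap H_l)+H_j=T$ for all $j>l$. Hence
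$$\dim(H_1\cap\ldots\cap H_{n+1})=n-(n+1)(n-\dim H)<0,$$
a contradiction.

\smallskip
\textbf{Step 3.} \emph{A single link suffices.}

Choose an admissible link $(o,e;t)$ with $\dim K_t(e)$ maximal, and suppose $K_t(e)\neq T(e)$. Take a $3$-circuit $(e,e',b)$ with $e'$ generic over $(F_0,e,t)$. Then $b$ is generic over $F_0$. By \eqref{partials}, we have $\partial b=Q\partial e+Q'\partial e'$ for bijections $Q,Q'$ defined over $\acl(e,e')$.

By Step 2, there is an admissible link $(o,e';t')$, independent from $(e,t)$ over $(F_0,e')$, such that $Q'K_{t'}(e')\not\subseteq QK_t(e)$. The tuples $(e,t)$, $(e',t')$ and $v$ are independent over $o$. So $(o,b,t,t')$ is coherent, with $o\notin\cl(t,t')$ and $b\in\cl(o,t,t')$. The associated map $T(o)\to T(b)$ is $A=QA_t+Q'A_{t'}$, and
$$T(Av/F_0,b)\supseteq T(Av/F_0,e,e')=QK_t(e)+Q'K_{t'}(e').$$
The group on the right is strongly connected and properly contains $QK_t(e)$. So its dimension exceeds $\dim K_t(e)$. In particular $A\neq0$, and $(o,b;tt')$ is an admissible link. This contradicts the maximality.
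\end{proof}

\subsection{Detecting tangency}\label{sectan}
A slope $A$ is a map definable in $\U$. We write $[A]$ for a canonical parameter of its graph. The next result represents the slope of a full link by an element of $M$, up to dimension zero.

\begin{prop}\label{code}
Let $(a,b;t)$ be a full link with slope $A$. Then there is an element $c\in\cl(a,b,t)$ such that
$$\dim(c/a,b)=\dim([A]/a,b)=\dim(c,[A]/a,b)=n.$$
\end{prop}
\begin{proof}
Replacing $t$ by an $\M$-basis of it, we may assume that its coordinates are generic. Put $x=(a,b)$ and $r=\rk(t/x)$.

Let $v$ be generic in $T(a)$ over $x$, and let $a^*=a+\eps v+\ldots$ be the image of $a$ under a deformation. Let $F$ be the algebraic closure of $x$ and the coefficients of $a^*$. After applying an automorphism over $x$ to $a^*$, we may assume that $F$ is independent from $t$ over $x$. Put $u=Av$. By fullness, $T(u/F)=T(b)$.

Let $s_1=t,s_2,s_3$ be conjugates of $t$ over $\acl(F,u)$ which are independent over this set. The slope $A_i$ of $(a,b;s_i)$ satisfies $A_iv=u$.

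\medskip\noindent\textbf{Claim.} \emph{For $i\neq j$ we have $\rk(s_i,s_j/x)\leqslant2r-1$.}
\begin{proof}[Proof of Claim]
We deform one of the two curves so that the point of tangency splits. By Lemma \ref{ift}, for each $i$ there is a deformation $h_i$ with $h_i(s_i)=s_i$ and $h_i(a)=a^*$. Then $h_i(b)\equiv b+\eps u$ modulo $\eps^2$. Put $b^*=h_j(b)$.

We construct a deformation $g$ which fixes $F$ pointwise and satisfies $gh_i(b)=b^*$. The identity satisfies this equation modulo $\eps^2$. Suppose $g$ satisfies it modulo $\eps^{l+1}$, where $l\geqslant1$. By Lemma \ref{series}(2), the coefficient $e$ of $\eps^{l+1}$ in $b^*-gh_i(b)$ lies in $T(b)=T(u/F)$. Choose $\partial\in\Der$ vanishing on $F$ with $\partial u=e$. Since $\partial b=0$, we have
$$\exp(\eps^l\partial)(h_i(b))\equiv h_i(b)+\eps^{l+1}e\pmod{\eps^{l+2}}.$$
So $g\circ\exp(\eps^l\partial)$ satisfies the equation modulo $\eps^{l+2}$. The limit of this process is the required $g$.

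Put $x^*=(a^*,b^*)$ and $s_i^*=g(s_i)$. The tuples
$$(x,s_j),\qquad(x^*,s_j)=h_j(x,s_j),\qquad(x,s_i^*)=g(x,s_i),\qquad(x^*,s_i^*)=gh_i(x,s_i)$$
all have the $\M$-type of $(x,t)$. Since $v\neq0$, we have $a^*\notin M$, so $a^*\notin\cl(x)$. Since $u$ is not a tuple from $F$, Lemma \ref{series}(1) gives $b^*\notin\cl(x,a^*)$. Thus $\rk(x^*/x)=2$.

On the other hand, $\rk(x^*,s_j/x)\leqslant r+1$. Hence $\rk(s_j/x,x^*)\leqslant r-1$, and the same holds for $s_i^*$. Therefore the tuple $w^*=(a,a^*,b,b^*,s_i^*,s_j)$ has rank at most $2r+2$. By Proposition \ref{collision}, its constant term $(a,a,b,b,s_i,s_j)$ has rank at most $2r+1$.
\end{proof}

Since $u\in\acl(F,s_i)$, we have $\dim(s_i/F,u)=n(r-1)$. Together with the Claim, this gives
$$n(3r-2)=\dim(s_1s_2s_3/F)\leqslant\dim(s_1s_2s_3/x)\leqslant n\rk(s_1s_2s_3/x)\leqslant n(3r-2).$$
So equality holds throughout. By Lemma \ref{coherent}, $s_1s_2s_3$ is independent from $F$ over $x$. Hence $v$ is generic in $T(a)$ over $(x,s_1,s_2)$, and $A_1v=A_2v$ implies $A_1=A_2$.

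The equalities also give
$$\rk(s_3/x,s_1,s_2)=\rk(s_3/x,s_1)=\rk(s_3/x,s_2)=r-1.$$
So the canonical base, in $\M$, of $\stp(s_3/x,s_1,s_2)$ is algebraic over $(x,s_1)$ and over $(x,s_2)$, but not over $x$. By weak elimination of imaginaries, there is an element
$$c\in\big(\cl(x,s_1)\cap\cl(x,s_2)\big)\setminus\cl(x).$$
By coherence, $\dim(c/x)=n$.

Both $c$ and $[A]$ lie in $\acl(x,s_1)\cap\acl(x,s_2)\subseteq\acl(F,u)$. Conversely, $u=Av$ is definable over $(F,[A])$. Hence $\dim([A]/F)=\dim(c,[A]/F)=n$. As $t$ is independent from $F$ over $x$, the same holds over $x$.
\end{proof}

\subsection{Field configuration}\label{secfieldcon}
We use the following theorem of Hrushovski. It combines the group configuration theorem \cite[Theorem 5.4.5]{Pi} with the definability of type-definable groups and the classification of faithful transitive actions on strongly minimal sets \cite[Corollary 5.19 and Theorem 3.27]{Po}. In its statement, all notions refer to $\M$ and are taken over a fixed set $B$.

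\begin{theorem}\label{fieldconf}
Let $f_1,f_2,f_3$ be tuples of rank $2$, and let $x_1,x_2,x_3$ be tuples of rank $1$. Call the triples
$$\{f_1,f_2,f_3\},\quad\{f_1,x_1,x_2\},\quad\{f_2,x_2,x_3\},\quad\{f_3,x_1,x_3\}$$
lines. Assume the following.
\begin{enumerate}
\item Each $f_i$ is algebraic over the other two. On each line $\{f,x,x'\}$ of the other three, $x$ and $x'$ are interalgebraic over $f$.
\item Every triple which is not a line is independent.
\item On each line $\{f,x,x'\}$ as in (1), $f$ is algebraic over the canonical base of $\stp(x,x'/f)$.
\end{enumerate}
Then $\M$ interprets an algebraically closed field.
\end{theorem}

\subsection{Interpretability of a field}\label{secfield}

\begin{proof}[Proof of Theorem \ref{main}]
Start with a generic $o\in M$. Using Proposition \ref{fullexists}, choose in turn
\begin{itemize}
\item full links $(o,a_1;s_0)$, $(a_1,e_1;s_1)$ and $(o,e_2;s_2)$;
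\item a $3$-circuit $(e_1,e_2,a_2)$;
\item full links $(a_2,e_3;s_3)$ and $(o,e_4;s_4)$;
\item a $3$-circuit $(e_3,e_4,a_3)$.
\end{itemize}
Each link is chosen independent, over its initial point, from everything before it. Let $B$ consist of $o$, the $a_i$ and the $e_i$, and put $X=(B,s_0,\ldots,s_4)$.

The tuple $X$ is coherent, and each $s_i$ is independent from everything chosen before its link. We have $\rk(X)=1+\sum_i\rk(s_i)$ and $\rk(B)=6$. Also, $s_i$ has rank $\rk(s_i)-1$ over the two endpoints of its link. Comparing ranks, we see that
\begin{equation}\label{indep}
s_i\text{ is independent from }\big(B,(s_j)_{j\neq i}\big)\text{ over the endpoints of its link.}
\end{equation}

Let $A_i$ be the slope of the link with parameter $s_i$. By \eqref{partials}, there are bijections $Q_i$, definable over $B$, such that $\partial a_2=Q_1\partial e_1+Q_2\partial e_2$ and $\partial a_3=Q_3\partial e_3+Q_4\partial e_4$. Put
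$$y=A_0,\qquad\varphi=(\varphi_1,\varphi_2)=(Q_1A_1,Q_2A_2),\qquad\psi=(\psi_1,\psi_2)=(Q_3A_3,Q_4A_4).$$
If $\partial\in\Der$ vanishes on $s=(s_1,\ldots,s_4)$, then
$$\partial a_2=\varphi_1\partial a_1+\varphi_2\partial o,\qquad\partial a_3=\psi_1\partial a_2+\psi_2\partial o.$$
If it also vanishes on $s_0$, then $\partial a_1=y\,\partial o$. We let pairs of maps act and compose as affine transformations:
$$\varphi y=\varphi_1y+\varphi_2,\qquad\psi\varphi=(\psi_1\varphi_1,\ \psi_1\varphi_2+\psi_2),\qquad\psi\varphi y=\psi_1(\varphi y)+\psi_2.$$
Then $\varphi y$, $\psi\varphi y$ and the two entries of $\psi\varphi$ are the maps associated in Section \ref{seccalc} to
$$(o,a_2;s_0s),\qquad(o,a_3;s_0s),\qquad(a_1,a_3;os),\qquad(o,a_3;a_1s).$$

These four triples are full links. Indeed, each of the four maps has the form $RA_i+R'$, with $i=0,0,1,2$ respectively. Here $R$ is bijective, and $R,R'$ are definable over $X_i=(B,(s_j)_{j\neq i})$. Let $v$ be generic over $X$ in the domain of $A_i$. Fullness and \eqref{indep} give $\dim(A_iv/X_i,v)=n$, so $\dim(RA_iv+R'v/X_i,v)=n$.

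Apply Proposition \ref{code} to these four links and to the five original ones. For each entry $L$ of the six objects
\begin{equation}\label{six}
\varphi,\quad\psi,\quad\psi\varphi,\quad y,\quad\varphi y,\quad\psi\varphi y,
\end{equation}
we obtain $c(L)\in\cl(X)$ with $\dim(c(L)/B,[L])=\dim([L]/B,c(L))=0$. By coherence, any entries $L_1,\ldots,L_l$ satisfy
\begin{equation}\label{transfer}
n\rk\big(c(L_1),\ldots,c(L_l)/B\big)=\dim\big([L_1],\ldots,[L_l]/B\big).
\end{equation}
We extend the notation $c(\cdot)$ to pairs, and check that the images of \eqref{six} satisfy Theorem \ref{fieldconf} over $B$.

Since $\varphi_1$ and $\psi_1$ are invertible, condition (1) follows from \eqref{transfer}.

For (2), each entry has dimension at most $n$ over $B$, and $(\varphi,\psi,y)$ has dimension $5n$ by \eqref{indep} and Proposition \ref{code}. A triple which is not a line has $5$, $4$ or $3$ entries. In the first case it defines $(\varphi,\psi,y)$. In the second case it does so together with one of $\varphi_1,\psi_1$. In the third case it does so together with both. So its dimension is $n$ times its number of entries. By \eqref{transfer}, this proves (2) and shows that the six ranks are as required.

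For (3), take an automorphism $\gamma$ fixing $\acl(B,s)$ such that $\gamma s_0$ is independent from $s_0$ over $(B,s)$. The tuple $(X,\gamma s_0)$ is coherent, so \eqref{transfer} still holds when we include the $\gamma$-images of the entries and of their elements $c(L)$. The parameters $[y]$ and $[\gamma y]$ are independent and of dimension $n$ over $B$, so $y\neq\gamma y$. By Lemma \ref{difference}, $y-\gamma y$ is surjective. Hence so is $\varphi y-\gamma(\varphi y)=\varphi_1(y-\gamma y)$.

Consider a line $\{\chi,x,\chi x\}$, where $(\chi,x)$ is $(\varphi,y)$, $(\psi,\varphi y)$ or $(\psi\varphi,y)$. We have
$$\chi_1(x-\gamma x)=\chi x-\gamma(\chi x),\qquad\chi_2=\chi x-\chi_1x.$$
As $x-\gamma x$ is surjective, $\chi$ is definable from $x$, $\chi x$ and their $\gamma$-images. Let $E\subseteq\cl(B,c(\chi))$ be a real tuple interalgebraic with the canonical base in (3). Then $c(\chi x)\in\cl(B,E,c(x))$, and $\gamma$ fixes $E$. By \eqref{transfer},
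$$c(\chi)\in\cl\big(B,E,c(x),\gamma c(x)\big).$$
By \eqref{indep}, the choice of $\gamma$ and \eqref{transfer}, the pair $(c(x),\gamma c(x))$ is $\M$-independent from $c(\chi)$ over $B$. Hence $c(\chi)\in\cl(B,E)$, which is (3). Theorem \ref{fieldconf} now gives the field.
\end{proof}

\section{Reducts and beyond}\label{secbeyond}

Theorem \ref{main} also applies to structures which are not strongly minimal. Every structure interpretable in a model of $\dcf_{0,m}$ is superstable, so the next statement covers all reducts of differentially closed fields.

\begin{cor}\label{reducts}
Let $\mathcal N$ be a superstable structure in a small language which is interpretable in $\U$.
\begin{enumerate}
\item Every non-locally modular minimal type in $\mathcal N^{\mathrm{eq}}$ is non-orthogonal to the generic type of an algebraically closed field interpretable in $\mathcal N$.
\item If $\mathcal N$ has finite U-rank, then $\mathcal N$ is one-based or interprets an algebraically closed field.
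\end{enumerate}
\end{cor}
\begin{proof}
By Buechler's dichotomy \cite[Ch.~2, \S3]{Pi}, a non-locally modular minimal type in a superstable theory has Morley rank one. So it is the generic type of a strongly minimal set. Theorem \ref{main} applies to this set with the structure induced from $\mathcal N$. The resulting field is infinite and internal to the set, which gives (1).

A theory of finite U-rank is one-based if all its minimal types are locally modular \cite[Ch.~2, \S5]{Pi}. So (2) follows from (1).
\end{proof}

For example, neither the strongly minimal sets of \cite{Hr} which refute Zilber's conjecture nor Baudisch's group \cite{Ba} can be interpreted in a model of $\dcf_{0,m}$ or $\dcfa$.

\begin{remark}
Two neighbouring cases of Problem \ref{problem} are not covered by our proof.
\begin{enumerate}
\item Characteristic $0$ is used in Lemma \ref{tangent}, where derivations detect algebraic dependence, and in the construction of deformations. Separably closed fields and difference fields of positive characteristic would require a treatment of inseparable links.
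\item Commutativity of the operators is used in Theorem \ref{hilbert}. With two free derivations, the map $x\mapsto(\delta_1x,\delta_2x)$ sends the line onto the plane. There is then no additive dimension of the kind needed for Claim 2 of Proposition \ref{collision}.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ba} A. Baudisch, \emph{A new uncountably categorical group}, Trans. Amer. Math. Soc. 348 (1996).
\bibitem{CS} P. Cassidy and M. Singer, \emph{A Jordan--H\"older theorem for differential algebraic groups}, J. Algebra 328 (2011).
\bibitem{Ca1} B. Castle, \emph{Restricted trichotomy in characteristic zero}, arXiv:2209.00730.
\bibitem{Ca2} B. Castle, \emph{The o-minimal Zilber conjecture in higher dimensions}, arXiv:2406.09285.
\bibitem{CHY} B. Castle, A. Hasson and J. Ye, \emph{Zilber's trichotomy in Hausdorff geometric structures}, arXiv:2405.02209.
\bibitem{CH} Z. Chatzidakis and E. Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999).
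\bibitem{Co} R. M. Cohn, \emph{A difference-differential basis theorem}, Canad. J. Math. 22 (1970).
\bibitem{EHP} P. Eleftheriou, A. Hasson and Y. Peterzil, \emph{Strongly minimal groups in o-minimal structures}, arXiv:1810.01650.
\bibitem{HaKo} A. Hasson and P. Kowalski, \emph{Strongly minimal expansions of $(\mathbb C,+)$ definable in o-minimal fields}, Proc. London Math. Soc. 97 (2008).
\bibitem{HOP} A. Hasson, A. Onshuus and S. Pinzon, \emph{Strongly minimal group relics of algebraically closed valued fields}, arXiv:2401.14618.
\bibitem{HS} A. Hasson and D. Sustretov, \emph{Incidence systems on Cartesian powers of algebraic curves}, preprint, 2017.
\bibitem{Hr} E. Hrushovski, \emph{A new strongly minimal set}, Ann. Pure Appl. Logic 62 (1993).
\bibitem{HSo} E. Hrushovski and \v{Z}. Sokolovi\'c, \emph{Minimal subsets of differentially closed fields}, unpublished manuscript.
\bibitem{HZ} E. Hrushovski and B. Zilber, \emph{Zariski geometries}, J. Amer. Math. Soc. 9 (1996).
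\bibitem{Jo1} J. Johnson, \emph{Differential dimension polynomials and a fundamental theorem on differential modules}, Amer. J. Math. 91 (1969).
\bibitem{Jo2} J. Johnson, \emph{K\"ahler differentials and differential algebra}, Ann. of Math. 89 (1969).
\bibitem{Ko} E. R. Kolchin, \emph{Differential Algebra and Algebraic Groups}, Academic Press, 1973.
\bibitem{KLMP} M. Kondratieva, A. Levin, A. Mikhalev and E. Pankratiev, \emph{Differential and Difference Dimension Polynomials}, Kluwer, 1999.
\bibitem{KR} P. Kowalski and S. Randriambololona, \emph{Strongly minimal reducts of valued fields}, J. Symb. Log. 81 (2016), 510--523.
\bibitem{LS1} O. Le\'on S\'anchez, \emph{On the model companion of partial differential fields with an automorphism}, Israel J. Math. 212 (2016).
\bibitem{LS2} O. Le\'on S\'anchez, \emph{Zilber dichotomy for $DCF_{0,m}$}, arXiv:2411.04801.
\bibitem{MP} D. Marker and A. Pillay, \emph{Reducts of $(\mathbb C,+,\cdot)$ which contain $+$}, J. Symb. Log. 55 (1990).
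\bibitem{McG} T. McGrail, \emph{The model theory of differential fields with finitely many commuting derivations}, J. Symb. Log. 65 (2000).
\bibitem{MPS} R. Moosa, A. Pillay and T. Scanlon, \emph{Differential arcs and regular types in differential fields}, J. Reine Angew. Math. 620 (2008).
\bibitem{Pi} A. Pillay, \emph{Geometric Stability Theory}, Oxford University Press, 1996.
\bibitem{PZ} A. Pillay and M. Ziegler, \emph{Jet spaces of varieties over differential and difference fields}, Selecta Math. 9 (2003).
\bibitem{Po} B. Poizat, \emph{Stable Groups}, American Mathematical Society, 2001.
\bibitem{Ra} E. Rabinovich, \emph{Definability of a field in sufficiently rich incidence systems}, QMW Maths Notes, 1993.
\end{thebibliography}

\end{document}
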